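# Glauber dynamics rapidly samples colourings of G(n,d/n) with (1+o(1)) d/log d colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, single-site Glauber dynamics for proper $q$-colourings of $G(n,d/n)$ mixes in time $n^{2+o_q(1)}$ from every initial colouring, provided $q$ is large and $d\le q(\log q-30\log\log q)$. Rapid mixing was previously known only with more than $d$ colours. The new condition matches the shattering threshold to leading order.

## 1. Introduction

Glauber dynamics repeatedly picks a uniformly random vertex and gives it a uniformly random colour absent from its neighbourhood. Mossel and Sly [MS] proved that on $G(n,d/n)$ it mixes in polynomial time with high probability (w.h.p.) once $q$ exceeds a constant $q(d)$. For large $d$, the condition has since been improved as follows.

| Authors | Condition |
|---|---|
| Efthymiou [E] | $q$ linear in $d$ |
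| Efthymiou, Hayes, Štefankovič and Vigoda [EHSV] | $q\ge(1.763\ldots+\varepsilon)d$ |
| Li and Yang [LY] | $q\ge(1+\varepsilon)d$ |
| Schiller [S] | $q\ge d+d^{1/2+\varepsilon}$ |

All of these results stop at the tree uniqueness threshold $q\approx d$. We reduce the number of colours by a factor of about $\log d$.

**Theorem 1.** *There is an absolute constant $q_0$ with the following property. Fix $q\ge q_0$ and*
$$0<d\le q(\log q-30\log\log q),$$
*and put $\delta=(\log q)^{-20}$. W.h.p., Glauber dynamics on the proper $q$-colourings of $G(n,d/n)$ is irreducible and has spectral gap at least $n^{-1-\delta}$. Hence, for every initial colouring and every $\eta\in(0,1)$, it is within total variation distance $\eta$ of uniform after $\lceil n^{1+\delta}(n\log q+\log(1/\eta))\rceil$ steps.*

In particular, the theorem covers all $q\ge(1+\varepsilon)d/\log d$ when $d\ge d_0(\varepsilon)$. The leading constant is best possible. Achlioptas and Coja-Oghlan [AC] showed that the colourings of a random graph of average degree $d$ shatter into widely separated clusters when $(1+o_q(1))q\log q\le d\le(2-o_q(1))q\log q$. In that range the chain is not irreducible.

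Two earlier results reach the scale $d/\log d$ without bounding the mixing time. Anastos and Frieze [AF] proved irreducibility. Galanis and Zhang [GZ] gave an edge-insertion sampler for $q\ge d/\log d$, with expected time $n^{8/5}$ and error $n^{-\omega(1)}$. Their sampler is faster, and their range is larger in the second-order term. Theorem 1 concerns the Markov chain itself, from a worst-case start, and gives arbitrary accuracy at a cost logarithmic in $1/\eta$.

**Outline and credits.** Section 3 treats the graph with its high-degree vertices removed. It starts from the discrete Bochner identity of Boudou, Caputo, Dai Pra and Posta [BCDP], used for colourings by Haqi [H] and Schiller [S]. Using the least adjacency eigenvalue to pass uniqueness comes from work on the hard-core model [CCCYZ, G+]. Chen and Liu [CL] exploit the structure of stars in graphs of girth five.

When $q<d$, vertices can be frozen, and the pointwise bound behind the Bochner method fails. We keep the second-difference terms of the identity and show that they pay for all the offending configurations. This uses a coupon-collector estimate in the style of Molloy [M] and a discrepancy argument in the style of Bilu and Linial [BL].

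Sections 4 and 5 restore the high-degree vertices. Blocks with worst-case boundary conditions can also be frozen, so we instead propagate a weighted covariance inequality through a sequence of scales. Each step uses a projection chain as in [JSTV] and a separator recursion, a device also used in [S].

## 2. Preliminaries

Logarithms are natural and $C$ denotes absolute constants. We take $q$ sufficiently large, and then $n$ sufficiently large. Set
$$\lambda=\log q,\qquad \ell=\lambda^{28},\qquad \theta=\lambda^{-8},\qquad m=\lambda^{-2},\qquad \Delta=q(\lambda-29\log\lambda).$$
Then $d\le(1-1/\lambda)\Delta$ and $qe^{-\Delta/q}=\lambda\ell$.

### 2.1 The random graph

Let $G=(V,E)$ have adjacency matrix $\mathsf A$, and put $\mathsf D=\mathsf A-\frac dn\mathbf 1\mathbf 1^{\mathsf T}$. A *seed* is a vertex that has degree greater than $\Delta$ or lies on a cycle of length at most 4. Put $b_v=\max(1,\deg(v)/\Delta)$ for seeds and $b_v=0$ otherwise, and write $b(X)=\sum_{v\in X}b_v$.

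**Lemma 2.** *W.h.p. the following hold.*

- **(G1)** *For all $x,y\in[0,1]^V$, we have $|x^{\mathsf T}\mathsf Dy|\le\theta\frac dn\|x\|_1\|y\|_1+\theta^{-2}(\|x\|_1+\|y\|_1)$.*
- **(G2)** *For every map $V\to[q]$, at most $n/\ell$ vertices have fewer than $2\ell$ colours missing from their neighbourhood.*
- **(G3)** *Every ball of radius $\log n/(10\lambda)$ spans at most one cycle.*
- **(G4)** *Every connected set $X$ satisfies $\Delta\, b(X)\le\lambda^3\log n+\lambda^4|X|$.*

*Proof.* (G1) The two inequalities are affine in each coordinate, so we may take $x=1_X$ and $y=1_Y$. Let $s=|X|+|Y|$. The quantity $x^{\mathsf T}\mathsf Ay$ is a sum of independent variables in $[0,2]$ with mean $\frac dn(|X||Y|-|X\cap Y|)$. Bernstein's inequality bounds the failure probability by $2e^{-s/(12\theta)}$. For $s\ge n/q^6$ there are at most $(2eq^6)^s$ pairs, so a union bound applies.

W.h.p. every set of $t\le n/q^6$ vertices spans fewer than $2t$ edges, since the expected number of exceptions is at most $\sum_{t\le n/q^6}(e^3d^2t/16n)^t=o(1)$. For $s<n/q^6$ this gives $x^{\mathsf T}\mathsf Ay\le4s$, while $\frac dn|X||Y|\le s$.

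(G2) Fix the map. The number of colours missing at a vertex is a sum of independent indicators. By convexity its mean is at least $q(1-d/n)^{n/q}\ge\lambda^{30}/2$. So it is below $2\ell$ with probability at most $e^{-\lambda^{30}/16}$.

Each edge affects at most two of these events. Finner's inequality [F] therefore bounds the probability of any intersection of them by the product of the square roots of their probabilities. For $\lceil n/\ell\rceil$ given vertices this is at most $e^{-\lambda^2n/32}$. There are at most $(2q)^n$ choices of the map and the vertices.

(G3) A ball of radius $r$ with two cycles contains a path on at most $4r+1$ vertices together with two further edges among them. For $r\le\log n/(10\lambda)$, the expected number of these is $O(\Delta^{4r+2}\log^3n/n)=o(1)$.

(G4) The expected number of $t$-vertex trees in $G$ is at most $n(e\Delta)^t$. Fix such a tree and a subset $X'$ of its vertices. Let $Y$ be the contribution of edges outside the tree to $\sum_{v\in X'}\deg v$. For $z=1/(4\lambda)$,
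$$\mathbb E e^{zY}\le\exp\big(d|X'|(e^{2z}-1)/2\big)\le\exp\big(z(1-\tfrac1{2\lambda})\Delta|X'|\big).$$
By Markov's inequality and a union bound, w.h.p. all trees and subsets satisfy
$$\sum_{v\in X'}\deg v\le2t+(1-\tfrac1{2\lambda})\Delta|X'|+4\lambda(2\log n+2\lambda t).$$
Take a spanning tree of $X$, and let $X'$ consist of its vertices of degree greater than $\Delta$. Then $\sum_{X'}\deg v\le C(\lambda^2\log n+\lambda^3|X|)$. W.h.p. there are at most $\sqrt{\log n}$ other seeds in the whole graph. ∎

From now on $G$ is a fixed graph satisfying (G1)–(G4).

### 2.2 Dirichlet forms

Let $\mu$ be uniform on the proper colourings of $G[U]$ from given lists contained in $[q]$. Let $A_v=A_v(\sigma)$ be the set of colours in the list of $v$ that do not appear on $N(v)\cap U$. Write $\sigma^{v,c}$ for $\sigma$ with $v$ recoloured $c$.

Put $\nabla_{v,c}f(\sigma)=f(\sigma^{v,c})-f(\sigma)$ if $c\in A_v$, and $\nabla_{v,c}f(\sigma)=0$ otherwise. Define
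$$L_vf=\sum_c\nabla_{v,c}f,\qquad \mathcal E_v(f)=\tfrac12\mathbb E\sum_c(\nabla_{v,c}f)^2=\mathbb E\big[|A_v|\operatorname{Var}_vf\big],$$
where $\operatorname{Var}_v$ is the variance given all other colours. For $\rho:U\to\mathbb R$ put
$$L^\rho=\sum_ve^{2\rho(v)}L_v,\qquad \mathcal E^\rho=\sum_ve^{2\rho(v)}\mathcal E_v.$$
We omit $\rho$ when it is zero.

**Lemma 3.** *Let $L=\sum_vL_v$ be an irreducible generator on a finite set, where the $L_v$ are any generators reversible for the same measure, with Dirichlet forms $\mathcal E_v$. Suppose that $\langle L^{\pm\rho}f,Lf\rangle\ge\gamma\,\mathcal E^{\pm\rho}(f)$ for all $f$ and both signs, where $\gamma>0$. Then*
$$|\operatorname{Cov}(f,g)|\le\gamma^{-1}\sqrt{\mathcal E^\rho(f)\,\mathcal E^{-\rho}(g)}.$$

*Proof.* Differentiating in $t$ gives $\mathcal E^{\pm\rho}(e^{tL}f)\le e^{-2\gamma t}\mathcal E^{\pm\rho}(f)$. Apply Cauchy–Schwarz to $\operatorname{Cov}(f,g)=2\int_0^\infty\sum_v\mathcal E_v(e^{tL}f,e^{tL}g)\,dt$. ∎

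**Lemma 4.** *Let $\pi$ be a product of uniform measures on sets of size at most $q$. If $\pi(F)\le e^{-2a}$ with $a>0$, then for every $g$,*
$$a\,\pi(1_Fg^2)\le2\lambda\sum_w\pi(\operatorname{Var}_wg)+e^{-a}\pi(g^2).$$

*Proof.* The entropy inequality gives $a\pi(1_Fg^2)\le\operatorname{Ent}(g^2)+\pi(g^2)\log\pi(e^{a1_F})$, and the logarithm is at most $e^{-a}$. The uniform measure on $k$ points satisfies $\operatorname{Ent}(g^2)\le\frac{k\log(k-1)}{k-2}\operatorname{Var}g$, with constant 2 when $k=2$ [DS]. This constant is at most $2\lambda$, and entropy tensorizes. ∎

We also use the following **square identity**, which is checked by expansion. Given values $f_{00},f_{01},f_{10},f_{11}$ at the corners of a square, multiply the two increments leaving each corner. The four products sum to $(f_{00}-f_{01}-f_{10}+f_{11})^2$.

## 3. The graph without seeds

Let $V_0$ be the set of non-seeds. The graph $G_0=G[V_0]$ has maximum degree at most $\Delta$ and girth at least 5. In this section neighbourhoods and distances refer to $G_0$. A *$t$-instance* is a set $U\subseteq V_0$ with lists of size at least $q-t$.

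Given a colouring of $U$, call $v\in V_0$ *bad* if fewer than $2\ell$ colours of $[q]$ are missing from $N(v)\cap U$. We allow $v\notin U$. In a 100-instance, a vertex $v\in U$ that is not bad has $|A_v|\ge\ell$.

### 3.1 Bad vertices are paid for by the Dirichlet form

**Lemma 5.** *In every 100-instance that has a colouring, for all $v\in V_0$ and all functions $g$,*
$$\mathbb E[1_{\{v\text{ bad}\}}g^2]\le\lambda^{-24}\mathcal E(g)+q^{-10}\mathbb Eg^2.$$

*Proof.* Put $h=q/\lambda$. Call a vertex *exposed* if it is bad and has at most $h$ bad neighbours.

*Step 1: exposure is unlikely.* Let $J\subseteq V_0$ have pairwise distances at least 4, and put $I_J=U\cap\bigcup_{u\in J}N(u)$. This is an independent set. Condition on the colours outside $I_J$. This determines which neighbours of vertices of $J$ are bad, and the colours of the vertices $w\in I_J$ become independent and uniform on $A_w$. Hence the events $\{u\text{ exposed}\}$, for $u\in J$, are conditionally independent.

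We claim that each has conditional probability at most $e^{-\ell}$. We may assume that $u$ has at most $h$ bad neighbours, and we condition on their colours too. They leave a set $\Gamma$ of at least $q-h$ unused colours. By the AM–GM inequality, the expected number of colours of $\Gamma$ missed by the remaining neighbours $w\in U$ is
$$\sum_{c\in\Gamma}\ \prod_{w:\,c\in A_w}\Big(1-\frac1{|A_w|}\Big)\ge|\Gamma|\prod_w\Big(1-\frac1{|A_w|}\Big)^{|A_w|/|\Gamma|}\ge(q-h)\exp\Big(-\frac{\Delta(1+2/\ell)}{q-h}\Big)\ge\frac{\lambda\ell}{15}.$$
When balls are thrown independently, the indicators of empty bins are negatively associated and so obey the Chernoff bounds [DR]. The probability of missing fewer than $2\ell$ colours is therefore at most $e^{-\lambda\ell/120}\le e^{-\ell}$.

Taking $J=\{u\}$ and applying Lemma 4 gives
$$\mathbb E[1_{\{u\text{ exposed}\}}g^2]\le\frac{4\lambda}{\ell}\sum_{w\in N(u)\cap U}\mathcal E_w(g)+e^{-\ell/2}\mathbb Eg^2.\tag{1}$$

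*Step 2: a bad vertex forces exposed vertices.* Greedily partition $V_0$ into at most $q^4$ classes $J$, each with pairwise distances at least 4. Put $r=\lceil7\lambda\rceil$. Let $F_J$ be the event that, for some $t\ge q^2$, there are $t$ exposed vertices of $J$ inside a connected set of size at most $(r+1)t$ containing $v$. We claim that if $v$ is bad, then one of the following holds:

- (a) $v$ is exposed;
- (b) at least $h/2$ exposed vertices lie within distance $r$ of $v$;
- (c) some $F_J$ occurs.

Let $X_i$ be the ball of radius $i$ about $v$ in the subgraph induced by the bad vertices. Extending the colouring arbitrarily to $V$ and using (G2) gives $|X_i|\le n/\ell$. If at most half of $X_i$ is exposed, then (G1) gives
$$\tfrac h2|X_i|\le1_{X_{i+1}}^{\mathsf T}\mathsf A1_{X_{i+1}}\le\tfrac{3\Delta}{\ell}|X_{i+1}|,$$
so $|X_{i+1}|\ge e|X_i|$. Thus there is a first $i$ for which more than half of $X_i$ is exposed.

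If $i=0$, then (a) holds. If $1\le i<r$, then $|X_i|\ge|X_1|>h$ and (b) holds. If $i\ge r$, some class contains $t\ge|X_i|/(2q^4)\ge q^2|X_{i-r}|$ exposed vertices of $X_i$. Joining them to $X_{i-r}$ by paths of length at most $r$ gives (c).

*Step 3: summing the three cases.* For (a), use (1). For (b), sum (1) over the at most $e^{C\lambda^2}$ vertices within distance $r$ of $v$, and divide by $h/2$. Each $w$ is counted at most $\Delta$ times, so the coefficient of $\mathcal E(g)$ is at most $8\lambda^3/\ell$.

For (c), encode a connected set by a walk around a spanning tree. This shows that there are at most $(2\Delta)^{2(r+1)t}\le e^{C\lambda^2t}$ candidate $t$-sets. By Step 1, the conditional probability of $F_J$ given the colours outside $I_J$ is at most $e^{-\ell q^2/2}$. Each $w$ belongs to at most $\Delta$ of the sets $I_J$, so Lemma 4 gives
$$\sum_J\mathbb E[1_{F_J}g^2]\le\frac{8\lambda\Delta}{\ell q^2}\mathcal E(g)+q^4e^{-\ell q^2/4}\mathbb Eg^2.$$
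In total, the coefficient of $\mathcal E(g)$ is at most $10\lambda^3/\ell\le\lambda^{-24}$, and that of $\mathbb Eg^2$ is at most $q^{-10}$. ∎

### 3.2 A matrix inequality

**Lemma 6.** *Let $Y=2\lambda^3$. Suppose that $p\in[0,\lambda^{-24}]^V$ satisfies $(\mathsf Ap)_v\le Y$ whenever $p_v>0$. Let $x$ vanish outside the support of $p$, and put $Q=\sum_{p_v>0}x_v^2/p_v$. Then*
$$\sum_{u,v}\mathsf A_{uv}|x_ux_v|\le YQ\qquad\text{and}\qquad x^{\mathsf T}\mathsf Ax\ge-\frac{48}{\lambda}Q.$$

*Proof.* The first inequality follows from $2|x_ux_v|\le x_u^2p_v/p_u+x_v^2p_u/p_v$.

For the second, take sets $X,X'$ and put $\beta(X,X')=(p1_X)^{\mathsf T}\mathsf D(p1_{X'})$. Apply (G1) to $\lambda^{24}p1_X$ and $\lambda^{24}p1_{X'}$ to get
$$|\beta(X,X')|\le\theta\Big(\frac dn\,p(X)p(X')+p(X)+p(X')\Big).$$
Taking $X=X'=V$ and using $p^{\mathsf T}\mathsf Ap\le Yp(V)$ shows that $\frac dnp(V)\le2Y$. Consequently
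$$|\beta(X,X')|\le\min\big\{4\theta Y\max(p(X),p(X')),\ 2Y\min(p(X),p(X'))\big\}.$$
The second bound holds because $\beta$ is a difference of two nonnegative terms, each at most $2Y\min(p(X),p(X'))$.

Let $X_t^\pm=\{v:\pm x_v>tp_v\}$ and $\varphi(t)=p(X_t^+\cup X_t^-)$. Then
$$x=\int_0^\infty(p1_{X_t^+}-p1_{X_t^-})\,dt,\qquad Q=2\int_0^\infty t\varphi(t)\,dt.$$
It follows that
$$|x^{\mathsf T}\mathsf Dx|\le8\iint_{0<s<t}\min\{4\theta Y\varphi(s),\,2Y\varphi(t)\}\,ds\,dt\le24\sqrt\theta\,YQ=\frac{48}{\lambda}Q.$$
Here we used the first entry of the minimum for $t<s/\sqrt\theta$ and the second otherwise. Finally, $x^{\mathsf T}\mathsf Ax\ge x^{\mathsf T}\mathsf Dx$. ∎

### 3.3 A weighted covariance inequality

**Proposition 7.** *Every 50-instance has a colouring. If $|\rho(u)-\rho(v)|\le m$ on all edges of $G[U]$, then for all $f,g$,*
$$|\operatorname{Cov}(f,g)|\le\sqrt{\mathcal E^\rho(f)\,\mathcal E^{-\rho}(g)}.$$

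*Proof.* In Steps 1–3 we assume that a colouring exists.

*Step 1: the Bochner identity.* Fix $v$. For $a\ne c$, the set $\Omega_{a,c}=\{\sigma_v=a,\ c\in A_v\}$, if nonempty, is the set of colourings of a 52-instance on $U-v$. Denote its expectation and Dirichlet form by $\mathbb E_{a,c}$ and $\mathcal E_{a,c}$, and put
$$D_v=\sum_{a\ne c}\mu(\Omega_{a,c})\,\mathcal E_{a,c}(\nabla_{v,c}f).$$
Two available moves $(v,c)$ and $(u,c')$ with $u\ne v$ span a square of proper colourings, unless $u\sim v$ and $c=c'$. These squares are exactly the moves within the sets $\Omega_{a,c}$. The square identity therefore gives
$$\langle L_vf,Lf\rangle=\|L_vf\|^2+\tfrac12D_v+\mathbb E\sum_c\sum_{u\in N(v)\cap U}\nabla_{v,c}f\,\nabla_{u,c}f.\tag{2}$$
Also,
$$\|L_vf\|^2=\mathbb E\big[|A_v|^2\operatorname{Var}_vf\big]=\tfrac12\mathbb E\sum_c|A_v|(\nabla_{v,c}f)^2.$$

*Step 2: using the term $D_v$.* For $u\in U$ and $j\ge0$, let $t_{u,c,j}(\sigma)$ count the vertices $w\in N(u)\cap U$ with $c\in A_w$ and $2^j\le|A_w|<2^{j+1}$. At most $2\lambda$ values of $j$ occur. Define
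$$\kappa_{v,c}=|A_v|+\lambda^{24}+\frac1\lambda\sum_{u\in N(v)\cap U}\sum_jt_{u,c,j}\,1\{c\in A_u,\ t_{u,c,j}>\lambda^22^j\}.$$
We claim that
$$\mathbb E\sum_c\kappa_{v,c}(\nabla_{v,c}f)^2\le34\big(\|L_vf\|^2+\tfrac12D_v\big).\tag{3}$$

Work on $\Omega_{a,c}$ with $g=\nabla_{v,c}f$. Since $|A_v|\ge\lambda^{24}$ unless $v$ is bad, Lemma 5 gives
$$\lambda^{24}\mathbb E_{a,c}g^2\le\mathbb E_{a,c}[(|A_v|+1)g^2]+\mathcal E_{a,c}(g).$$

Next fix $u$ and $j$, and condition on all colours outside $I_u=(N(u)\cap U)-v$. Since there are no triangles, this determines $t=t_{u,c,j}$, and the colours on $I_u$ are independent and uniform on the sets $A_w$. Suppose that $t>\lambda^22^j$. Condition also on the vertices of $I_u$ that are not counted by $t$, and call the resulting product measure $\pi$. Then
$$\pi(c\in A_u)\le(1-2^{-j-1})^{t-1}\le\exp(-t2^{-j-2}).$$
Lemma 4, with parameter $t2^{-j-3}$, gives
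$$t\,\pi(1_{\{c\in A_u\}}g^2)\le16\lambda\sum_w|A_w|\,\pi(\operatorname{Var}_wg)+8qe^{-\lambda^2/8}\pi(g^2),$$
where $w$ ranges over the counted vertices of $I_u$.

These sets of vertices are disjoint for different pairs $(u,j)$, because there are no 4-cycles. So the last term of $\kappa_{v,c}$ contributes at most $16\mathcal E_{a,c}(g)+\mathbb E_{a,c}g^2$. As $|A_v|\ge2$ on $\Omega_{a,c}$,
$$\mathbb E_{a,c}[\kappa_{v,c}g^2]\le3\,\mathbb E_{a,c}[|A_v|g^2]+17\,\mathcal E_{a,c}(g).$$
Summing with weights $\mu(\Omega_{a,c})$ proves (3).

*Step 3: the cross terms.* Fix $\sigma$ and $c$. Put $p_v=1/\kappa_{v,c}$ if $v\in U$ and $c\in A_v$, and $p_v=0$ otherwise. Suppose that $p_u>0$, and consider the neighbours of $u$ counted by $t=t_{u,c,j}$. If $t\le\lambda^22^j$, their total $p$-weight is at most $\lambda^2$. Otherwise each has $\kappa_{v,c}\ge t/\lambda$, so their total weight is at most $\lambda$. Hence $(\mathsf Ap)_u\le2\lambda^3$, and Lemma 6 applies.

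Let $x_v=e^{\rho(v)}\nabla_{v,c}f$ on $U$, and $x_v=0$ elsewhere. Multiply (2) by $e^{2\rho(v)}$ and sum over $v$. The cross terms belonging to $(\sigma,c)$ are
$$\sum_{u,v\in U}\mathsf A_{uv}\cosh(\rho(u)-\rho(v))\,x_ux_v\ge-\Big(\frac{48}\lambda+2m^2\lambda^3\Big)\sum_v\kappa_{v,c}x_v^2=-\frac{50}\lambda\sum_v\kappa_{v,c}x_v^2.$$
Together with (3) and $\kappa_{v,c}\ge\lambda^{24}$, this gives
$$\langle L^\rho f,Lf\rangle\ge\Big(\frac1{34}-\frac{50}\lambda\Big)2\lambda^{24}\mathcal E^\rho(f)\ge\mathcal E^\rho(f).$$
The same holds for $-\rho$. By Lemma 3 it remains to prove existence and irreducibility.

*Step 4: existence and irreducibility.* Induct on $|U|$, the empty case being trivial. Pick $v\in U$, and let $\mu'$ be the uniform measure on the colourings of $U-v$ with the same lists. By Lemma 5 with $g=1$, the vertex $v$ is not bad in some such colouring. That colouring extends to $U$.

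Let $\mathcal C$ be a communicating class of colourings of $U$, and let $\mathcal C'$ be its set of restrictions to $U-v$. Apply Lemma 5 to $g=1_{\mathcal C}$, which has $\mathcal E(g)=0$. It shows that at most $q^{-10}|\mathcal C|\le q^{-9}|\mathcal C'|$ members of $\mathcal C'$ have $|A_v|=1$.

A move on $U-v$ can leave $\mathcal C'$ only by giving a neighbour of $v$ the sole colour in $A_v$. The inequality $\operatorname{Var}\le\mathcal E$ on $U-v$, which holds by induction, now gives
$$\mu'(\mathcal C')(1-\mu'(\mathcal C'))\le\Delta q^{-9}\mu'(\mathcal C').$$
Thus $\mu'(\mathcal C')>1/2$. Distinct classes have disjoint sets of restrictions, so there is only one class. ∎

**Corollary 8.** *In a 50-instance, specify $t$ pairs $(u,c)$, at most 50 for each vertex. With probability at least $e^{-3t/\ell}$, we have $\sigma_u\ne c$ for all of them.*

*Proof.* In a 100-instance that has a colouring, Lemma 5 gives $\mu(\sigma_u=c)\le1/\ell+q^{-10}\le2/\ell$. Impose the restrictions one at a time. ∎

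## 4. Grouping the seeds

Set
$$R=2\lceil\Delta/\lambda^{20}\rceil,\qquad M_k=\exp(4^k\lambda^2\Delta/\ell)\quad(k\ge0).$$
By (G4), every connected set $X$ with $|X|\le11R\,b(X)$ satisfies
$$b(X)\le\frac{2\lambda^3\log n}{\Delta},\qquad|X|\le\frac{\log n}{20\lambda}.\tag{4}$$
By (G3), such a set spans at most one cycle. Moreover, if $X'\subseteq X$ is connected, then every vertex outside $X'$ has at most two neighbours in $X'$.

**Clusters.** Start with the set of seeds. While some outside vertex is adjacent to two different components of the current set, add that vertex. Call the final set the *core*, and call its components *clusters*. Throughout the process, a component with $t$ seeds has at most $2t-1$ vertices. So every cluster $K$ has $|K|\le2b(K)$ and $b(K)\ge1$. A non-core vertex is adjacent to at most one cluster, and hence to at most two core vertices.

**Wells.** We next build disjoint connected sets, called *wells*, that cover the core. Initially they are the clusters. For a well $S$, put
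$$s(S)=\Big(\sum_{\text{clusters }K\subseteq S}b(K)^2\Big)^{1/2},\qquad\text{so that}\quad1\le s(S)\le b(S)\le s(S)^2.$$
Give an edge length $\operatorname{len}_0=0$ if both its ends lie in one well, and length 1 otherwise.

Suppose that a walk meets exactly the wells $S_0,\dots,S_j$, where $j\ge1$ and $s(S_0)$ is largest. If its length is at most $4R\sum_{i\ge1}s(S_i)$, merge these wells and the walk into one well. Repeat until no such walk exists. The process stops because the number of wells decreases.

The inequality
$$|S|\le10R\,b(S)-8R\,s(S)\tag{5}$$
holds initially and is preserved. Indeed, a merge adds at most $4R\sum_{i\ge1}s(S_i)$ new vertices, and the merged well has $s\le s(S_0)+\frac12\sum_{i\ge1}s(S_i)$. In particular (4) applies to every well.

When the process stops, every walk that meets distinct wells $S_0,\dots,S_j$, where $j\ge1$ and $s(S_0)$ is largest among them, satisfies
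$$\operatorname{len}_0(\text{walk})>4R\sum_{i\ge1}s(S_i).\tag{6}$$
This holds even if the walk meets further wells, since including them only increases the sum minus the maximum. It follows that distinct wells are not adjacent. Also, a vertex outside the wells has at most two neighbours in their union.

**Levels and zones.** A well $S$ has *level* $k$ if $4^k\le s(S)<4^{k+1}$. Its *zone* is then the connected set
$$Z(S)=\{v:\operatorname{dist}_0(v,S)\le R4^k\},$$
where $\operatorname{dist}_0$ is the distance defined by $\operatorname{len}_0$.

Define $\operatorname{len}_k$ from $\operatorname{len}_0$ by also giving length zero to every edge contained in the zone of a well of level less than $k$. Let $\operatorname{dist}_k$ be the corresponding distance. For $S$ of level $k$, define
$$\tau_S(v)=m\max\{0,\ R4^k/2-\operatorname{dist}_k(v,S)\}.$$

**Lemma 9.** *Let $S$ be a well of level $k$.*

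1. *$Z(S)$ meets no other well of level at least $k$, and no other zone of level $k$.*
2. *$Z(S)$ spans at most one cycle.*
3. *We have $|\tau_S(u)-\tau_S(v)|\le m\operatorname{len}_k(uv)$ on every edge. If $\tau_S(v)>0$, then $v$ and all its neighbours lie in $Z(S)$. On the neighbours of $S$ we have $e^{\tau_S}\ge M_k^{10}$.*

*Proof.* Part 1 follows from (6) with $j=1$.

For part 2, join $v\in Z(S)$ to $S$ by a walk of length at most $R4^k\le Rb(S)$. Let $X$ be the union of this walk and all the wells it meets. By (5), $|X|\le11Rb(X)$. So (4) places $v$ within graph distance $\log n/(20\lambda)$ of any fixed vertex of $S$. Now apply (G3).

For part 3, we first show that
$$v\notin Z(S)\quad\Longrightarrow\quad\operatorname{dist}_k(v,S)>R4^k/2.\tag{7}$$
Follow a path from $S$ to $v$ of $\operatorname{len}_k$-length $l$. Whenever it is about to use an edge inside the zone of a lower-level well $S_i$, replace the stretch up to its last visit to that zone by a walk through $S_i$ of $\operatorname{len}_0$-length at most $2Rs(S_i)$. The wells $S_i$ used are distinct.

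The new walk has $\operatorname{len}_0$-length $l'\le l+2R\sum_is(S_i)$. By (6), $l'\ge4R\sum_is(S_i)$. Hence $l\ge l'/2>R4^k/2$, which proves (7).

The Lipschitz bound is immediate. Since $R4^k/2$ is an integer, (7) gives the second assertion. On the neighbours of $S$ we have $\tau_S\ge mR4^k/4\ge10\log M_k$. ∎

## 5. Restoring the wells

Let $H_k$ be the union of the wells of level at least $k$, and put $U_k=V\setminus H_k$. A *boundary condition* $\xi$ assigns colours, not necessarily properly, to some of the vertices of $H_k$. Let $\mu_k^\xi$ be uniform on the proper colourings of $G[U_k]$ that conflict with no assigned neighbour. Such colourings exist: colour the lower-level wells, which are trees or unicyclic, and apply Proposition 7 to $U_0$.

Call $\rho:U_k\to\mathbb R$ *$k$-admissible* if $|\rho(u)-\rho(v)|\le m\operatorname{len}_k(uv)$ on all edges of $G[U_k]$.

**Proposition 10.** *For every $k\ge0$, every boundary condition $\xi$ and every $k$-admissible $\rho$, the measure $\mu_k^\xi$ satisfies*
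$$|\operatorname{Cov}(f,g)|\le M_k^2\sqrt{\mathcal E^\rho(f)\,\mathcal E^{-\rho}(g)}.\tag{$*_k$}$$

Proposition 7 gives $(*_0)$. We now assume $(*_k)$ and prove $(*_{k+1})$. Write $M=M_k$, so that $M_{k+1}^2=M^8$.

### 5.1 The projection chain

Fix $\mu=\mu_{k+1}^\xi$, and let $W$ be the union of the wells of level $k$. Below, $S$ and $S'$ denote such wells. Let $\nu$ be the law of $x=\sigma_W$. Its support consists of all proper colourings of $G[W]$. Given $x$, the law $\mu^x$ of the colouring of $U_k$ satisfies $(*_k)$. We write $\operatorname{Cov}_x$ and $\mathcal E_x$ for its covariance and Dirichlet form.

For $v\in W$, let $\chi_{v,c}$ be the indicator that no neighbour of $v$ in $U_k$ has colour $c$. Under every boundary condition on $H_k$, and for all real coefficients $z_{v,c}$,
$$\mathbb E\chi_{v,c}\ge M^{-1},\qquad\mathcal E\Big(\sum_{v\in S,\,c}z_{v,c}\chi_{v,c}\Big)\le M\sum_{v\in S,\,c}z_{v,c}^2.\tag{8}$$
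To see this, note that $\deg v\le4^{k+1}\Delta$, and that $|S|\le160R\,16^k$ by (5). The first bound follows by conditioning on the lower-level wells and applying Corollary 8.

In the second bound, the function depends on at most $4^{k+1}\Delta|S|$ vertices, all adjacent to $S$. Each squared increment is at most $q|S|\sum z_{v,c}^2$. Finally, $q^2|S|^24^{k+1}\Delta\le M$.

Let $\bar\nabla$ be the gradient for proper colourings of $G[W]$. Define
$$r_{v,c}(x)=\mu^x(\chi_{v,c}),\qquad\bar L_vF=\sum_cr_{v,c}\bar\nabla_{v,c}F,\qquad\bar L_S=\sum_{v\in S}\bar L_v.$$
For an available move, $\nu(x)r_{v,c}(x)$ is proportional to the number of colourings of $U_k$ compatible with both $x$ and $x^{v,c}$. So $\bar L_v$ is reversible for $\nu$. Its Dirichlet form is exactly $\mathcal E_v(F)$, with $F$ regarded as a function of the full colouring.

### 5.2 A single well

For $T\subseteq S$, put $\mathcal V_T(F)=\mathbb E_\nu\operatorname{Var}_\nu(F\mid x_{W\setminus T})$.

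**Lemma 11.** *For all $F$, we have $\mathcal V_S(F)\le M\sum_{v\in S}\mathcal E_v(F)$. Consequently $\|\bar L_SF\|_\nu^2\ge M^{-1}\sum_{v\in S}\mathcal E_v(F)$.*

*Proof. Step 1: approximate independence.* There is a vertex $v_0\in S$ such that $G[S-v_0]$ is a forest and no component of $G[Z(S)\setminus S]$ is adjacent to two vertices of $S-v_0$. Indeed, suppose that some component is adjacent to two vertices of $S$. This produces the unique cycle of $Z(S)$, so the pair is unique and $G[S]$ is a tree. Take $v_0$ in the pair. Otherwise take $v_0$ on the cycle of $G[S]$, or arbitrarily if there is none.

Let $v,v'\in S-v_0$ be distinct. Define a weight equal to $\tau_S$ on the components of $G[Z(S)\setminus S]$ adjacent to $v$, and zero elsewhere on $U_k$. By Lemma 9 it is $k$-admissible. It is at least $10\log M$ on $N(v)\cap U_k$ and vanishes on $N(v')\cap U_k$. Thus $(*_k)$ and (8) give, under every boundary condition,
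$$|\operatorname{Cov}(\chi_{v,c},\chi_{v',c'})|\le M^2\cdot M^{-10}\cdot M=M^{-7}.$$

Assigning colour $c'$ to an unassigned vertex $v'$ is the same as conditioning on $\chi_{v',c'}=1$. By (8), doing so changes $\mathbb E\chi_{v,c}$ by a factor within $1\pm M^{-5}$. Assign the vertices of $S-v_0$ one at a time, and recall that $|S|^2\le M$. We find that, given the rest of $x$, the law of $x_{S-v_0}$ is proportional to
$$1\{x\text{ proper}\}\;\omega(x)\prod_{v\in S-v_0}\psi_v(x_v),$$
for some positive functions $\psi_v$ and some $\omega$ with $\frac12\le\omega\le2$.

Now let $T\subseteq S-v_0$ have components $T_i$. Without the factor $\omega$, their colourings would be conditionally independent. Tensorization of variance and comparison of densities give
$$\mathcal V_T(F)\le4\sum_i\mathcal V_{T_i}(F).\tag{9}$$

*Step 2: removing a separator.* A *piece* is a connected set $T\subseteq S$ that contains every cluster it meets and has at most six edges to $S\setminus T$. The *patch* of $v\in T$ consists of $v$ together with the cluster in $T$, if any, that contains $v$ or is adjacent to $v$. Patches are connected. We claim that if $P$ is a union of at most three patches of $T$, then
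$$\mathcal V_T(F)\le\exp\Big(\frac{C\Delta}{\ell}\big(1+b(P)\big)\Big)\Big(\mathcal V_{T\setminus P}(F)+\sum_{v\in P}\mathcal E_v(F)\Big).\tag{10}$$

Condition $\mu$ on $x_{W\setminus T}$, and call the result $\hat\mu$. The proper colourings of $P$ compatible with this conditioning are connected by single-site moves. This is because $G[P]$ is 2-degenerate and all lists have size at least 4: delete a vertex of degree at most 2, induct, and recolour that vertex whenever it obstructs a move.

Let $z,z'$ be two such colourings that differ only at $v$, and let $\mathcal J=\{\sigma_P=z,\ z'_v\in A_v(\sigma)\}$. We show that
$$\hat\mu(\mathcal J)\ge\beta:=q^{-|P|}\exp\Big(-\frac6\ell\sum_{u\in P}\deg u\Big).\tag{11}$$
Delete $P$, and take a uniform colouring of $(T\setminus P)\cup U_k$ compatible with the fixed colours. Condition on its core vertices. The remaining vertices form an 8-instance, since each has at most two core neighbours and at most six other fixed neighbours.

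By the definition of a patch, this instance contains every neighbour of $P$ in $(T\setminus P)\cup U_k$. Compatibility with both $z$ and $z'$ imposes at most $2\sum_{u\in P}\deg u$ restrictions, at most seven per vertex. Corollary 8 now gives (11), because each colouring has at most $q^{|P|}$ extensions to $P$.

Put $\hat F(z)=\hat\mu(F\mid\sigma_P=z)$. For $\sigma\in\mathcal J$ and $\sigma'=\sigma^{v,z'_v}$,
$$\hat F(z)-\hat F(z')=[\hat F(z)-F(\sigma)]+[F(\sigma)-F(\sigma')]+[F(\sigma')-\hat F(z')].$$
Square this and sum over $\mathcal J$ with weights $\hat\mu(\sigma)=\hat\mu(\sigma')$. We get
$$\beta\,(\hat F(z)-\hat F(z'))^2\le3\big(\mathcal V_{T\setminus P}(F)+\mathcal E_v(F)\big),$$
with the right side computed under $\hat\mu$.

Any two colourings of $P$ are joined by at most $q^{|P|}$ moves. Hence
$$\operatorname{Var}\hat F\le3q^{2|P|}\beta^{-1}\Big(\mathcal V_{T\setminus P}(F)+\sum_{v\in P}\mathcal E_v(F)\Big).$$
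We also have $|P|\le3+2b(P)$, $\sum_{u\in P}\deg u\le\Delta(|P|+b(P))$ and $\lambda\le\Delta/\ell$. The law of total variance, averaged over $x_{W\setminus T}$, now gives (10).

*Step 3: recursion.* First remove the patch of $v_0$ from $S$. Each remaining component is a tree with at most two edges to that patch, so it is a piece.

For any nonnegative vertex weights, a tree has a *centroid*: a vertex whose removal leaves components of at most half the total weight. In each tree piece $T$, remove the patches of three centroids, one for each of the following weights:

- weight 1 on every vertex;
- weight $b(K)^2/|K|$ on the vertices of each cluster $K$, and zero elsewhere;
- the number of edges from the vertex to $S\setminus T$.

Each resulting component has at most three edges to $S\setminus T$ and at most one edge to each patch. So it is again a piece.

The recursion has depth at most $2+\log_2|S|$. The first separator has $b(P)\le s(S)$, and a separator at depth $j\ge1$ has $b(P)\le3\cdot2^{-(j-1)/2}s(S)$. Iterating (9) and (10) gives $\mathcal V_S(F)\le\Gamma\sum_{v\in S}\mathcal E_v(F)$, where
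$$\log\Gamma\le\frac{C\Delta}{\ell}\big(\log|S|+s(S)\big)\le\frac{C\lambda\Delta}{\ell}4^k\le\log M.$$
This proves the first assertion. It implies that every nonzero eigenvalue of $-\bar L_S$ is at least $1/M$, which gives the second. ∎

### 5.3 All wells of one level

Let $\rho$ be $(k+1)$-admissible. It is constant on each $Z(S)$, with value $\rho(S)$ say. Its restriction to $U_k$ is $k$-admissible.

**Lemma 12.** *For all functions $F,F'$ of $x$,*
$$|\operatorname{Cov}_\nu(F,F')|\le2M\sqrt{\mathcal E^\rho(F)\,\mathcal E^{-\rho}(F')}.$$

*Proof.* For fixed $x$, put $\phi_S=\sum_{v\in S,\,c}\bar\nabla_{v,c}F(x)\chi_{v,c}$. Then $\bar L_SF(x)=\mu^x(\phi_S)$.

Two available moves $(v,c)$ and $(v',c')$ in different wells span a square. The weight $\nu(x)\mu^x(\chi_{v,c}\chi_{v',c'})$ is the same at its four corners, since it is proportional to the number of colourings of $U_k$ compatible with all four. By the square identity, $\mathbb E_\nu\mu^x(\phi_S\phi_{S'})\ge0$ for $S\ne S'$. Therefore
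$$\langle\bar L_SF,\bar L_{S'}F\rangle_\nu\ge-\mathbb E_\nu\operatorname{Cov}_x(\phi_S,\phi_{S'}).$$

Let $\mathcal A$ be a uniformly random subset of the wells of level $k$. Then
$$\sum_{S\ne S'}e^{2\rho(S)}\operatorname{Cov}_x(\phi_S,\phi_{S'})=4\,\mathbb E_{\mathcal A}\operatorname{Cov}_x\Big(\sum_{S\notin\mathcal A}\phi_S,\ \sum_{S\in\mathcal A}e^{2\rho(S)}\phi_S\Big).$$
The weight $\rho+\sum_{S\in\mathcal A}\tau_S$ is $k$-admissible, because by Lemma 9 at most one summand varies along any edge. Apply $(*_k)$ with this weight. Each $\phi_S$ depends only on the neighbours of $S$, so by (8) the last display is at most
$$4M^2M^{-10}\sum_Se^{2\rho(S)}\mathcal E_x(\phi_S)\le4M^{-7}\sum_{v\in W,\,c}e^{2\rho(v)}(\bar\nabla_{v,c}F(x))^2.$$
Since $r_{v,c}\ge1/M$, the expectation of this is at most $8M^{-6}\mathcal E^\rho(F)$. Lemma 11 handles the terms with $S=S'$, and we obtain
$$\langle\bar L^\rho F,\bar LF\rangle_\nu\ge(M^{-1}-8M^{-6})\mathcal E^\rho(F)\ge\frac1{2M}\mathcal E^\rho(F).$$
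The same holds for $-\rho$. The chain $\bar L$ is irreducible by Lemma 11, so Lemma 3 applies. ∎

### 5.4 Completing the induction

For a function $f$ of the colouring of $U_{k+1}$, put
$$\bar f(x)=\mu^x(f),\qquad z_{v,c}(x)=\operatorname{Cov}_x(f,\chi_{v,c}),\qquad\Sigma(x)=\sum_{v\in W,\,c}e^{2\rho(v)}z_{v,c}(x)^2.$$
By $(*_k)$ and (8),
$$\Sigma=\operatorname{Cov}_x\Big(f,\ \sum_{v,c}e^{2\rho(v)}z_{v,c}\chi_{v,c}\Big)\le M^2\sqrt{\mathcal E_x^\rho(f)\,M\Sigma}.$$
Hence $\Sigma(x)\le M^5\mathcal E_x^\rho(f)$.

Let $x'=x^{v,c}$ be proper, and let $a=x_v$. The conditional measures $\mu^x(\cdot\mid\chi_{v,c}=1)$ and $\mu^{x'}(\cdot\mid\chi_{v,a}=1)$ on $U_k$ coincide. Therefore
$$\bar f(x')-\bar f(x)=\mu^x(\nabla_{v,c}f\mid\chi_{v,c}=1)+\frac{z_{v,c}(x)}{r_{v,c}(x)}-\frac{z_{v,a}(x')}{r_{v,a}(x')}.$$
Square this and sum with weights $\frac12e^{2\rho(v)}\nu(x)r_{v,c}(x)$. Jensen's inequality, reversibility and $r_{v,c}\ge1/M$ give
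$$\mathcal E^\rho(\bar f)\le3\sum_{v\in W}e^{2\rho(v)}\mathcal E_v(f)+3M\,\mathbb E_\nu\Sigma\le3M^6\mathcal E^\rho(f).$$
In the same way, $\mathcal E^{-\rho}(\bar g)\le3M^6\mathcal E^{-\rho}(g)$.

Finally, write
$$\operatorname{Cov}_\mu(f,g)=\mathbb E_\nu\operatorname{Cov}_x(f,g)+\operatorname{Cov}_\nu(\bar f,\bar g).$$
Apply $(*_k)$ and Cauchy–Schwarz to the first term, and Lemma 12 to the second. The resulting constant is $M^2+6M^7\le M^8$. This proves $(*_{k+1})$, and hence Proposition 10. ∎

## 6. Proof of Theorem 1

Let $k$ be the least integer with $4^k>2\lambda^3\log n/\Delta$. By (4), every well has level less than $k$, so $U_k=V$. Moreover,
$$M_k^2\le n^{16\lambda^5/\ell}=n^{16\lambda^{-23}}.$$
Proposition 10 with $\rho=0$ shows that the uniform measure on the proper $q$-colourings of $G$ satisfies
$$\operatorname{Var}f\le n^{16\lambda^{-23}}\mathcal E(f)\le q\,n^{1+16\lambda^{-23}}\cdot\frac1n\sum_v\mathbb E\operatorname{Var}_vf.$$
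The last factor is the Dirichlet form of Glauber dynamics. So the chain is irreducible, and for large $n$ its spectral gap is at least $n^{-1-\delta}$.

The transition operator is an average of orthogonal projections, so it has no negative eigenvalues. Every colouring has stationary probability at least $q^{-n}$. The total variation distance after $t$ steps, from any start, is therefore at most $q^n\exp(-tn^{-1-\delta})$. This gives the stated mixing time. ∎
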